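\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ev}{ev}

\title{Log Kodaira dimension from Gromov--Witten invariants}
\author{Claude}
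\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ and let $L$ be an ample $\Q$-divisor.
We show that the Iitaka dimension $\kappa$ of $K_X+L$ depends only on the symplectic deformation class of $X$
and the cohomology class of $L$.
So the log Kodaira dimension of the complement of an ample normal crossing divisor, whatever its value,
is a symplectic invariant of the polarized compactification.
When $0\le\kappa<n$ we find a sequence of genus zero Gromov--Witten invariants growing like $T^d d^{-(n-\kappa)/2}$.
In particular the quantum period of a Fano manifold determines its dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Kodaira dimensions are the first invariants used to classify algebraic varieties,
and one would like to know which of them can be recovered from the underlying symplectic manifold.
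For surfaces the Kodaira dimension depends only on the smooth structure \cite{FM}.
In higher dimensions the starting point is the theorem of Koll\'ar and Ruan (\cite{Ko2} and \cite{Ru})
that Gromov--Witten invariants detect uniruledness.
Rational connectedness has been approached in a similar way in \cite{Vo}, \cite{Ti} and \cite{Ta},
and the Kodaira dimension of threefolds in \cite{Wu}.

McLean \cite{McL} asked the same question for the log Kodaira dimension $\overline{\kappa}$ of a smooth affine variety.
He proved invariance for acyclic surfaces and obtained an upper bound for a class of threefolds.
Related later work includes \cite{Cho} and \cite{LN}.
McLean's method produces a covering family of rational curves with one or two punctures.
In dimension $n$ such a family shows that $\overline{\kappa}=-\infty$ or that $\overline{\kappa}<n$,
but it cannot tell the values $0,1,\dots,n-1$ apart.

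Here we recover every value, in every dimension, when the boundary is ample.
Let $X$ be a smooth projective variety of dimension $n$ and let $L$ be an ample $\Q$-divisor.
The Iitaka dimension $\kappa=\kappa(K_X+L)$ is the log Kodaira dimension of $X$ with a general boundary in the class $L$.
We show that $\kappa$ is preserved by any symplectic deformation equivalence which preserves the class of $L$
(Corollary \ref{cor:invariance}).
If $K_X+L$ is nef then $\kappa$ can be read off from cup products.
In general there are flips and divisorial contractions between $X$ and the singular model on which this can be done,
and we make no assumptions about them.

The invariance comes from a formula.
Let $p_\beta=\langle \psi^{c_1(\beta)-2}\,\mathrm{pt}\rangle_{0,1,\beta}$ be the genus zero descendant invariant of a point, and put
\[ w_d:=d!\sum_{c_1(\beta)=L\cdot\beta=d}p_\beta .\]
We prove the following (Theorem \ref{thm:main}):
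\begin{enumerate}
\item $\kappa=-\infty$ exactly when $p_\beta\neq0$ for some $\beta$ with $c_1(\beta)>L\cdot\beta$.
\item If $\kappa=n$ then every $w_d$ vanishes.
\item If $0\le\kappa<n$ then there is a $T>0$ such that, along the multiples of some integer,
\[ w_d=T^d\,d^{-(n-\kappa)/2+o(1)}. \]
\end{enumerate}

When $L=-K_X$ the $w_d$ are the coefficients of the regularized quantum period.
Hence the quantum period of a Fano manifold determines its dimension (Corollary \ref{cor:fano}).
Coates, Kasprzyk and Veneziale \cite{CKV} found experimental evidence for this and proved asymptotics of this form
for toric varieties of Picard rank one and two.
Other asymptotic results, such as those of \cite{LKH}, assume that a mirror is given. No mirror is used here.

Taking $L$ to be an ample normal crossing divisor $D$, we find that $\overline{\kappa}(X\setminus D)$
is a symplectic invariant of $(X,[D])$ (Corollary \ref{cor:affine}).
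McLean's question concerns symplectomorphisms of the affine varieties themselves.
These need not extend to any compactification, and we do not settle the question in that form.

The proof has two main ingredients.
The first is that the smooth locus of a variety of Fano type contains very free rational curves (Theorem \ref{thm:smoothlocus}).
For surfaces this is due to Keel and McKernan \cite{KMc},
and free curves of higher genus were constructed by Jovanovic, Lehmann and Riedl \cite{JLR}.
We give a full proof in all dimensions because we need it, without claiming priority for the statement.
It implies that the curves counted by $w_d$ fill up a fiber of the Iitaka fibration.

The second ingredient is a study of curves through two general points of this fiber.
Here we use the actual fundamental class of the closure of the space of irreducible curves, and not the virtual class.
The resulting numbers are non-negative, and they satisfy a relation of Lee and Pandharipande \cite{LP} in which the dimension of the fiber appears.
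They do not obey the splitting axiom, but we show that they form matrices of finite rank (Theorem \ref{thm:finiterank}).
These three properties, together with B\'ezout inequalities, determine the exponent of $d$.

Section \ref{sec:smoothlocus} constructs rational curves in smooth loci.
Section \ref{sec:gw} expresses $w_d$ as the volume of a space of curves through a point.
Curves through two points are treated in Section \ref{sec:twopoints}, and the growth of $w_d$ is found in Section \ref{sec:growth}.
The results stated above are deduced in Section \ref{sec:logkodaira}.
An appendix lists what we use about derived stacks.

\section{Rational curves in the smooth locus} \label{sec:smoothlocus}

We work over $\C$ and use the terminology of \cite{KM}.
An open set is called {\it big} if its complement has codimension at least $2$.
A non-constant map $f$ from $\P^1$ to a smooth variety is {\it free} if $f^*T$ is nef, and {\it very free} if $f^*T$ is ample.
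We will use these standard facts \cite[II.3, II.7]{Ko1}:
\begin{enumerate}
\item A general member of a dominant family is free. It is very free if the family joins general pairs of points.
\item A general deformation of a free curve lies in any given big open set and is transverse to any given divisor.
\item A map from a nodal curve of genus zero with $H^1(f^*T)=0$ is unobstructed and can be smoothed.
\end{enumerate}
They hold with the same proofs if the target is a smooth Deligne--Mumford stack. Our source curves never have stacky points.

\begin{defn}
A {\bf standard pair} is a normal projective variety $Y$ with a divisor $\Delta=\sum(1-\frac1{m_i})\Delta_i$, where the $m_i$ are positive integers.
It is of {\bf Fano type} if there is an effective $\Q$-divisor $\Theta$ with $(Y,\Delta+\Theta)$ klt and $-(K_Y+\Delta+\Theta)$ ample.
Let $U\subset Y$ be the big open set on which $Y$ and the support of $\Delta$ are smooth.
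We write $\cU(Y,\Delta)$ for the stack obtained from $U$ by taking an $m_i$-th root of each $\Delta_i$.
\end{defn}

So a map from a smooth curve to $Y$, with image not inside $\Delta$, lifts to $\cU(Y,\Delta)$ exactly when it lands in $U$
and the pullback of each $\Delta_i$ is divisible by $m_i$.

\begin{theorem} \label{thm:smoothlocus}
Let $(Y,\Delta)$ be a standard pair of Fano type with $\dim Y>0$.
Then $\cU(Y,\Delta)$ contains a free rational curve.
If $\Delta=0$ then it contains a very free rational curve.
\end{theorem}

A small modification changes $\cU(Y,\Delta)$ only in codimension $2$, so we assume from now on that $Y$ is $\Q$-factorial.
The proof needs four lemmas.
The first two give curves of higher genus which move with a point fixed. Results of this kind are known (see \cite{Ou} and \cite{JLR}).
The third turns these curves into rational curves with one bad point, and the fourth is used to remove that point.

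\begin{lemma} \label{lem:morifiber}
Let $V$ be a $\Q$-factorial variety of Fano type, $V^o$ a big open subset of its smooth locus and $P\neq0$ an effective divisor.
Then there is a birational map from $V$ to a Mori fiber space whose general fiber $\Phi$ has the following properties:
\begin{enumerate}
\item $\Phi$ is a klt Fano variety on which $P$ is ample.
\item A big open subset $\Phi^o$ of the smooth locus of $\Phi$ embeds in $V^o$ with trivial normal bundle.
\item $\Phi^o$ contains a smooth projective curve $C$ such that $T_\Phi|_C$ is ample.
\end{enumerate}
\end{lemma}
\proof of Lemma \ref{lem:morifiber}.
By \cite[Corollary 1.3.2]{BCHM} we can run a minimal model program for $-P$.
It ends with a fibration $V'\to S$ of relative Picard number one for which $P$ is relatively ample.
The variety $V'$ is $\Q$-factorial and of Fano type, and a big open subset of it embeds in $V^o$. This gives (1) and (2).

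Let $Q$ be the quotient of minimal slope in the Harder--Narasimhan filtration of $T_\Phi$ with respect to $-K_\Phi$, and let $k$ be its rank.
This filtration is defined on the generic fiber, so $\det Q$ comes from a divisor on $V'$.
Hence it is $\Q$-linearly equivalent to a multiple of $K_\Phi$.
Suppose that $\deg Q\le0$. Then $k<\dim\Phi$, and the subsheaf $(\det Q)^\vee$ of the sheaf of reflexive $k$-forms is ample or torsion.
It cannot be ample, by Bogomolov--Sommese vanishing \cite[Theorem 7.2]{GKKP}.
If it is torsion then its cyclic cover is a klt Fano variety with a non-zero reflexive $k$-form.
Such a variety is rationally connected \cite{Zh} and so has no such form \cite[Theorem 5.1]{GKKP}.

Therefore all the slopes of $T_\Phi$ are positive.
By \cite{Fl} the same holds on a general complete intersection curve $C\subset\Phi^o$ of high degree,
and then $T_\Phi|_C$ is ample by \cite{Ha}.
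\qed

\begin{lemma} \label{lem:moving}
Let $(Y,\Delta)$ be as in Theorem \ref{thm:smoothlocus}.
Let $K$ be an algebraic closure of $\C(Y)$ and let $p\in Y(K)$ be the generic point.
Then over $K$ there is a pointed smooth projective curve $(C,b)$ and an irreducible family of maps $C\to\cU(Y,\Delta)$
sending $b$ to $p$, such that the derivative at $b$ is not constant in the family.
\end{lemma}
\proof of Lemma \ref{lem:moving}.
Let $\pi:V\to Y$ be the Seifert $\C^*$-bundle of the $\Q$-divisor $\sum\Delta_i/m_i$, compactified by two sections $V_0,V_\infty$
(see \cite[Section 9.3]{Ko3}).
Locally over $Y$ it is the quotient of $Y'\times\P^1$ by a cyclic group acting freely in codimension one,
where $Y'\to Y$ is the cyclic cover defined by this $\Q$-divisor.
So $\pi$ has one dimensional fibers, $\pi^*\Delta_i$ is divisible by $m_i$, and
\[ K_V+V_0+V_\infty\sim_\Q\pi^*(K_Y+\Delta). \]
For small $\eta>0$ the boundary $(1-\eta)(V_0+V_\infty)+\pi^*\Theta$ shows that $V$ is of Fano type.
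Let $V^o$ be the smooth locus of $\pi^{-1}(U)$. It is big and it maps to $\cU(Y,\Delta)$.
Apply Lemma \ref{lem:morifiber} to a small $\Q$-factorialization of $V$, with $P$ the pullback of an ample divisor on $Y$.
Then $\pi$ is non-constant on $\Phi^o$.

Choose $b\in C$, spread out $C\subset\Phi^o$ over a finitely generated subring of $\C$, and reduce at a general closed point.
Let $f$ be the composition of the inclusion with a power of the Frobenius endomorphism of $C$, of degree $q$.
Since $T_\Phi|_C$ is ample, every line bundle quotient of $f^*T_\Phi$ has degree at least a fixed positive multiple of $q$.
By Serre duality $H^1(f^*T_\Phi(-2b))=0$ for large $q$.
So the scheme of morphisms is smooth over the base ring at $f$, and there is a map $C\to\Phi^o$ over $\C$ with the same vanishing.
Its deformations realize a dense open set of $1$-jets at $b$.

Composing with $\pi$ gives a family of the required kind based at a very general point of $Y$.
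Such data are parametrized by countably many varieties, so they also exist at the geometric generic point.
\qed

The next proof starts with an algebraic version of Brody's rescaling.
We then let the base point depend on the coordinate of the curve, as one does with sprays in Oka theory.

\begin{lemma} \label{lem:affinelines}
Let $(Y,\Delta)$ be as in Theorem \ref{thm:smoothlocus}.
There is a dominant family of non-constant maps $\P^1\to Y$ whose restrictions to $\A^1$ lift to $\cU(Y,\Delta)$.
\end{lemma}
\proof of Lemma \ref{lem:affinelines}.
By Lemma \ref{lem:moving} there is a map $f:C\to\cU(Y,\Delta)$ over $K((\epsilon))$ with $f(b)=p$ whose derivative at $b$ has a pole in $\epsilon$.
Embed $Y$ in $\P^N$ and lift $p$ to $\hat p\in K^{N+1}$.
Extend $f^*\cO(1)$ to a line bundle over $K[[\epsilon]]$ and clear denominators.
In a local coordinate $y$ at $b$, the map $f$ is then given by
\[ F=\sum_{k\ge0}F_ky^k,\qquad F_k\in K[[\epsilon]]^{N+1},\qquad F_0=\lambda\hat p .\]
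The pole of the derivative gives $\val F_1<\val\lambda$.
So $\theta:=\max_{k\geq1}(\val\lambda-\val F_k)/k$ exists and is positive.
After taking a root of $\epsilon$ it is an integer.

Consider the rings
\[ R^+=K[y][[\epsilon]],\qquad R^-=K[[y^{-1}]][[\epsilon]],\qquad R=K((y^{-1}))[[\epsilon]]. \]
The vector $F^+:=\lambda^{-1}F(\epsilon^\theta y)$ has entries in $R^+$.
Its reduction $\bar F$ modulo $\epsilon$ is a polynomial of some degree $d\ge1$ with $\bar F(0)=\hat p$.
Put $F^-:=y^{-d}\bar F$, which has entries in $R^-$. These vectors have the following properties:
\begin{enumerate}[(a)]
\item $F^+$ defines a morphism $\Spec R^+[\epsilon^{-1}]\to Y$ which lifts to $\cU(Y,\Delta)$.
\item $F^-$ defines a morphism $\Spec R^-\to Y$ which sends the complement of $\{y^{-1}=0\}$ to $U\setminus\Delta$.
\end{enumerate}
Both properties are preserved by $\C$-algebra automorphisms of $R^\pm$ which fix $\epsilon$ and $y^{\pm1}$.

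The two morphisms $\Spec R\to Y$ agree modulo $\epsilon$. We will make them equal.
Let $\partial_1,\dots,\partial_n$ be a basis of the $\C$-derivations of $K$, acting on coefficients.
The vectors $\partial_i\bar F$ span the tangent space of $Y$ at $y=0$, because $p$ is the generic point.
Hence they span it over $K((y^{-1}))$.
If the morphisms agree modulo $\epsilon^k$ then their difference modulo $\epsilon^{k+1}$ is
$\epsilon^k\sum_i\sigma_i\partial_i\bar F$ with $\sigma_i\in K((y^{-1}))$.
Since $K((y^{-1}))=K[y]+K[[y^{-1}]]$, we can remove this difference by applying automorphisms
$\exp(\epsilon^k\sum_i\sigma_i^\pm\partial_i)$ of $R^\pm$.

In the limit we have $F^+=hy^dF^-$ with $h\in1+\epsilon R$.
Factor $h=h^+h^-$ with $h^\pm\in1+\epsilon R^\pm$.
Then $F^+/h^+=y^dh^-F^-$ is a polynomial of degree $d$ in $y$ with coefficients in $K[[\epsilon]]^{N+1}$.
Each closed point of $\P^1_{K((\epsilon))}$ is a point of $\Spec R^+[\epsilon^{-1}]$ or of $\Spec R^-[\epsilon^{-1}]$, with the same completed local ring.
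So by (a) and (b) this polynomial defines a map of degree $d$ from $\P^1_{K((\epsilon))}$ to $Y$, which lifts to $\cU(Y,\Delta)$ over $\A^1$.
It sends $0$ to the generic point of $Y$. Spreading it out over $\C$ gives the family.
\qed

\begin{lemma} \label{lem:contract}
Let $(X,\Delta+E+E')$ be a projective $\Q$-factorial dlt pair, where $(X,\Delta)$ is standard, $E$ is prime and $E'$ is reduced.
Let $X\to\bar X$ be a $(K_X+\Delta+E+E')$-negative extremal contraction with exceptional divisor $E$.
Assume that:
\begin{enumerate}
\item The first assertion of Theorem \ref{thm:smoothlocus} holds in dimension less than $\dim X$.
\item $\cU(X,\Delta+(1-\frac1k)(E+E'))$ contains a free curve for every $k$.
\end{enumerate}
Then $\cU(\bar X,\Delta+(1-\frac1k)E')$ contains a free curve for every $k$.
\end{lemma}
\proof of Lemma \ref{lem:contract}.
Fix $k$. Consider a codimension $2$ point of $X$ lying on $E$.
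If it lies on $E'$ then the pair is normal crossing there.
Otherwise the pair is plt. It is then a cyclic quotient of a smooth germ in which $E$ is smooth and $\Delta$ has at most one branch,
this branch being transverse to $E$ (see \cite[Section 3.3]{Ko3}).

So there is a smooth Deligne--Mumford stack $\cX$, lying over a big open subset of $X$ which contains a big open subset of $E$,
with two properties. It agrees with $\cU(X,\Delta+(1-\frac1k)E')$ in codimension one, and $E$ defines a smooth divisor $\cE\subset\cX$.
In codimension one $\cE$ agrees with $\cU(E,\Delta_E)$, where $\Delta_E$ is the different of $\Delta+(1-\frac1k)E'$.

For small $\eta>0$ the pair $(X,\Delta+E+(1-\eta)E')$ is plt and its log canonical class is negative on the contracted curves.
By adjunction, a component of a general fiber of $E\to\bar X$ is a standard pair of Fano type when we equip it with $\Delta_E$.
By (1) there is a free curve $\Gamma:\P^1\to\cE$ which is contracted in $\bar X$.
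Let $-c<0$ be the degree of $\cO(\cE)$ on $\Gamma$.
Let $\cX_c$ be obtained from $\cX$ by taking a $c$-th root $\cE_c$ of $\cE$.
Then $\Gamma$ and its deformations lift to $\cE_c$, and the normal bundle of $\cE_c$ has degree $-1$ on them.
Hence $H^1(\Gamma^*T_{\cX_c})=0$.

By (2), applied with $ck$ in place of $k$, the stack $\cX_c$ contains free curves.
Choose a general one $f$ of minimal degree on $\cE_c$, and suppose that this degree is positive.
Then $f$ meets $\cE_c$ at a general point, and we attach a deformation of $\Gamma$ there.
The resulting nodal curve has $H^1(T_{\cX_c})=0$ because $f$ is free.
Such nodal curves dominate $X$, so a general smoothing is free. Its degree on $\cE_c$ is one less than that of $f$, which is a contradiction.
Hence $f$ is disjoint from $\cE_c$, and it gives the required curve on $\bar X$.
\qed

\proof of Theorem \ref{thm:smoothlocus}.
We prove the first assertion by induction on the dimension.
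Let $\P^1\times S\to Y$ be the family from Lemma \ref{lem:affinelines}.
If its general member sends $\infty$ into $U$ then we compose with $y\mapsto y^k$, for a sufficiently divisible $k$, and we are done.

Otherwise the order of vanishing along $\{\infty\}\times S$ restricts to a multiple of a divisorial valuation of $\C(Y)$ centered in $Y\setminus U$.
Choose a log resolution $X_0\to Y$ which is an isomorphism over $U$ and on which this valuation is a divisor.
Let $E_0$ be the reduced exceptional divisor, and keep the name $\Delta$ for strict transforms.
Composing the family with $y\mapsto y^k$ shows that $\cU(X_0,\Delta+(1-\frac1k)E_0)$ contains a free curve for every $k$.

Now run a minimal model program with scaling for $K_{X_0}+\Delta+E_0$ over $Y$.
Since $E_0$ supports a relatively anti-ample divisor, this is also the program of a klt pair, and it terminates \cite{BCHM}.
Since $(Y,\Delta)$ is klt and $\Q$-factorial, it contracts every component of $E_0$ and ends at $Y$.
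The existence of free curves for every $k$ is preserved by flips, because free curves can be moved off sets of codimension $2$.
It is preserved by divisorial contractions by Lemma \ref{lem:contract}. This proves the first assertion.

Let $\Delta=0$, and let $Y\dashrightarrow S$ be the rational quotient by chains of free curves in the smooth locus \cite[IV.4]{Ko1}.
Suppose that $\dim S>0$. A non-constant function on $S$ gives a pencil on $Y$ without fixed part. Let $P$ be a member of it.
A general deformation of any free curve avoids the base locus and is contracted by the pencil, so every free curve has degree $0$ on $P$.
But Lemma \ref{lem:morifiber} and the first assertion, applied to $\Phi$, give a free curve of positive degree on $P$.
Hence $S$ is a point. So two general points are joined by a chain of free curves, and smoothing such chains gives very free curves.
\qed

\section{Gromov--Witten invariants through a point} \label{sec:gw}

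Let $X$ be a smooth projective variety and $L$ an ample $\Q$-divisor.
The {\it degree} of a curve or class $\beta$ means $L\cdot\beta$. We call $\beta$ {\it tight} if $c_1(\beta)=L\cdot\beta$.
For $c_1(\beta)\ge2$ we put
\[ p_\beta:=\int_{[\Mbar_{0,1}(X,\beta)]^{\rm vir}}\psi_1^{c_1(\beta)-2}\ev_1^*[\mathrm{pt}]
=\int_{[\Mbar_{0,2}(X,\beta)]^{\rm vir}}\psi_1^{c_1(\beta)-1}\ev_1^*[\mathrm{pt}], \]
where the second equality is the string equation.
For $d\geq2$ we let $w_d$ be $d!$ times the sum of $p_\beta$ over the tight classes of degree $d$.
Genus zero descendants are determined by the primary invariants \cite{KoMa}, and the algebraic primary invariants agree with the symplectic ones
(\cite{LT} and \cite{Si}). So $p_\beta$ is invariant under symplectic deformation.

We will compute these numbers using spaces of based maps.
For flag varieties this point of view appears in \cite{Br}.
An enumerative reading of quantum periods, from the side of mirror symmetry, is given in \cite{Ma}.

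Fix $\ell$ so that $\ell L$ is very ample and $T_X(\ell L)$ is globally generated, and embed $X$ in $\P^N$ using $\ell L$.
Let $p\in X$ be very general and lift it to $\hat p\in\C^{N+1}$.
For $d\in\frac1\ell\Z_{>0}$ let $Q_d$ be the affine space of polynomials
\[ F(x)=\hat p\,x^{\ell d}+F_1x^{\ell d-1}+\dots+F_{\ell d},\qquad F_i\in\C^{N+1}. \]
Give $F_i$ weight $i$. A {\it cone} is an effective cycle $V$ on $Q_d$ which is invariant under the corresponding $\C^*$ action.
It defines a cycle $\P(V)$ on the weighted projective stack $\P(Q_d)$. If $V$ has pure dimension $i\geq1$ then we put
\[ \vol(V):=\int_{\P(V)}c_1(\cO(1))^{i-1}. \]

Let $(C,x_1,x_2,f)$ be a genus zero stable map of degree $d$ with $f(x_1)=p$.
A non-zero tangent vector at $x_1$ determines a function $x$ on $C$ which has a simple pole at $x_1$ and vanishes at $x_2$.
Represent $f$ by a polynomial in $x$ on the component through $x_1$.
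For each tree of degree $e$ attached to this component at $x=a$, multiply by $(x-a)^{\ell e}$.
This gives a point of $Q_d$, and by stability it is not the fixed point $\hat p\,x^{\ell d}$.
By the main lemma of \cite{Gi} we obtain a morphism
\[ \mu:\ev_1^{-1}(p)\to\P(Q_d),\qquad \mu^*c_1(\cO(1))=\psi_1 .\]
It is an embedding on the locus of irreducible curves.

Let $S_d\subset Q_d$ be the cone over the image of $\mu$.
Let $S_d(e)\subset S_d$ be the part where the greatest common divisor of the entries of $F$ has degree $\ell e$.
Let $Z_d=Z_d(p)\subset S_d$ be the closure of the set of tight maps $\P^1\to X$ of degree $d$ sending $\infty$ to $p$.
These maps are free, so $Z_d$ has pure dimension $d$. Consider the condition:
\begin{equation} \label{eq:star}
c_1(\beta)\le L\cdot\beta\quad\text{for every class $\beta$ of a free curve.} \tag{$*$}
\end{equation}

\begin{theorem} \label{thm:volume}
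If \eqref{eq:star} fails then $p_\beta>0$ for some $\beta$ with $c_1(\beta)>L\cdot\beta$.
If \eqref{eq:star} holds then $p_\beta=0$ for all such $\beta$, and $w_d=d!\vol(Z_d)$.
\end{theorem}

This follows from a dimension count.

\begin{lemma} \label{lem:dimension}
If \eqref{eq:star} holds then $\dim S_d(e)\le d-e/2$ for all $e\ge0$.
If \eqref{eq:star} holds for curves of degree less than $d$ then $\dim S_d(e)\le\max(1,d-e/2)$ for all $e>0$.
\end{lemma}
\proof of Lemma \ref{lem:dimension}.
The rational curves of degree at most $d$ which are not free lie in a closed set $X^{\rm nf}\subset X$ not containing $p$.
A point of $S_d(e)$ is determined by a based map $f_0:\P^1\to X$ of degree $d-e$ and by the positions and degrees of the attached trees.
The map $f_0$ is constant or free, so it varies in dimension $c_1(f_0)\le d-e$.

A tree of positive degree with no free component lies in $X^{\rm nf}$. Its position is then one of the finitely many points of $f_0^{-1}(X^{\rm nf})$.
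Each other tree of positive degree contributes at most one parameter and contains a free curve.
A free curve has $c_1\ge2$, so it has degree at least $2$ whenever \eqref{eq:star} applies to it.
Hence there are at most $e/2$ such trees.
Under the weaker hypothesis the only exception is a single free curve of degree $d$ attached to a constant map, and this gives dimension $1$.
\qed

\proof of Theorem \ref{thm:volume}.
The virtual class restricts to a class of dimension $c_1(\beta)-1$ on $\ev_1^{-1}(p)$,
and $p_\beta$ is the degree of its pushforward by $\mu$.
On the locus of irreducible curves it is the fundamental class.
Let $d=L\cdot\beta$ and suppose that $\dim S_d(e)<c_1(\beta)$ for all $e>0$.
Then $p_\beta$ is the volume of the closure of the set of based maps $\P^1\to X$ in the class $\beta$.

If \eqref{eq:star} holds then by Lemma \ref{lem:dimension} this applies to all $\beta$ with $c_1(\beta)\geq d$,
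and there are no such maps when $c_1(\beta)>d$.
If \eqref{eq:star} fails then it applies to a class $\beta$ of smallest degree violating \eqref{eq:star}, and we get $p_\beta>0$.
\qed

We will also need the following form of B\'ezout's inequality.

\begin{lemma} \label{lem:bezout}
Let $V$ be a cone of pure dimension, and let $\Lambda$ be the common zero set of homogeneous functions of weight at most $w$.
Let $V'$ be a reduced union of irreducible components of $V\cap\Lambda$, all of positive dimension and of codimension $c$ in $V$.
Then $\vol(V')\le w^c\vol(V)$.
\end{lemma}
\proof of Lemma \ref{lem:bezout}.
We may assume that $V$ is irreducible and $c>0$. Then one of the functions is non-zero on $V$.
Its divisor is a cone containing $V'$, of volume at most $w\vol(V)$. Now use induction on $c$.
\qed

\section{Curves through two points} \label{sec:twopoints}

In this section and the next we assume that $(X,L)$ satisfies \eqref{eq:star} and that $X$ contains a tight very free curve.
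We write $m=\dim X$.

Let $(p,p')\in X\times X$ be very general.
Let $W_d\subset\Mbar_{0,2}(X)$ be the closure of the locus of tight curves of degree $d$ which have irreducible domain and send $(x_1,x_2)$ to $(p,p')$.
These curves are very free, so $W_d$ has pure dimension $d-m-1$.
For $k\in\frac1\ell\Z$ let $D_k$ be the boundary divisor where a node separates $x_1$ from $x_2$, with degree $k$ on the side of $x_1$.
It is an effective Cartier divisor on $W_d$.
For integers $a,b\ge1$ and $j\in\frac1\ell\Z$ we define
\[ g(a,b):=\int_{W_{a+b+m-1}}\psi_1^{a-1}\psi_2^{b-1},\qquad
M^j(a,b):=\int_{W_{a+b+m}}D_{a+j}\,\psi_1^{a-1}\psi_2^{b-1}, \]
and $M:=\sum_jM^j$.

Both $\psi_1$ and $\psi_2$ are pulled back from ample classes, so all these numbers are non-negative.
By Lemma \ref{lem:dimension} the image of $D_k$ under $\mu$ has dimension at most $k-1$, and the analogous bound holds at $x_2$.
Hence $M^j=0$ unless $0\le j\le m$.
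Exchanging $p$ and $p'$ gives $M^j(a,b)=M^{m-j}(b,a)$.
When $M(a,b)>0$ we put $\delta(a,b):=\sum_jjM^j(a,b)/M(a,b)$, and otherwise we put $\delta(a,b):=m/2$. So
\begin{equation} \label{eq:symmetry}
0\le\delta(a,b)\le m,\qquad \delta(a,b)+\delta(b,a)=m .
\end{equation}

The divisor relation of Lee and Pandharipande \cite[Theorem 1]{LP} says that
$\ev_2^*L=\ev_1^*L+d\psi_1-\sum_k(d-k)D_k$.
The evaluation maps are constant on $W_d$. So $d\psi_1=\sum_k(d-k)D_k$, and similarly $d\psi_2=\sum_kkD_k$.
With $d=a+b+m$ this gives
\begin{equation} \label{eq:LP}
\begin{aligned}
d\,g(a+1,b)&=\big(b+\delta(b,a)\big)M(a,b),\\
d\,g(a,b+1)&=\big(a+\delta(a,b)\big)M(a,b).
\end{aligned}
\end{equation}

The following theorem takes the place of the splitting axiom.

\begin{theorem} \label{thm:finiterank}
For each $j$ the infinite matrix $\big(M^j(a,b)\big)_{a,b\ge1}$ has finite rank.
\end{theorem}

We will show that, outside a set which does not affect these numbers, $[W_d]$ is pulled back from a stack which does not depend on $d$.
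We first construct this stack. The facts about derived stacks that we use are listed in the appendix.

Put $h:=2m+2$. Consider prestable genus zero curves with two marked points, in which each component has a label in $\frac1\ell\Z_{\ge0}$.
Labels add when a node is smoothed. Such curves form a stack which is \'etale over the stack of prestable curves (compare \cite{Co}).
We use two versions of it:
\begin{enumerate}
\item In $\fB$ the labels sum to $2h$, and the components through $x_1$ or $x_2$ are called {\it main}.
\item In $\fB'$ the labels sum to $h$, and only the component through $x_1$ is called {\it main}.
\end{enumerate}
All other components are called {\it bubbles}. In both cases we require that a bubble with label $0$ has at least three special points.
These stacks are smooth and of finite type.
Gluing two curves at their second marked points gives a finite unramified map $\fB'\times\fB'\to\fB$ onto a divisor.

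Let $\cC\to\fB$ be the universal curve. Its total space is smooth.
Over the generic point of a boundary divisor the curve has two components.
Take the closure of each such component not containing $x_i$, with multiplicity $\ell$ times its label,
and sum over all boundary divisors. Call the result $\mathcal D_i$.
The degree of $\cO(-\mathcal D_i)$ on any bubble is then $\ell$ times its label.
Let $\cW\subset\cC$ be defined by the ideal
\[ \mathcal I:=\cO(-\mathcal D_1)+\cO(-\mathcal D_2). \]
It contains all the bubbles, and it meets main components only in nodes.

Let $\cY$ be the open part of the derived mapping stack $\Map_\fB(\cW,X)$ on which the degree of each bubble equals its label.
Over smooth curves $\cW$ is empty and $\cY\to\fB$ is an isomorphism. We let $\overline\cY\subset\cY$ be the closure of this open part.

Now fix $d$ and $k$. Given a stable map of degree $d$, label each component by its degree.
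Then subtract $k-h$ from the label of the component through $x_1$, and $d-k-h$ from that of the component through $x_2$.
Let $\cM$ be the open part of the derived stack of stable maps on which the resulting labels are non-negative.
Restriction to $\cW$ is a quasi-smooth map $\rho:\cM\to\cY$.

\begin{lemma} \label{lem:smoothing}
Let $S$ be an irreducible component of $\rho^{-1}(\overline\cY)$ which dominates $X\times X$ under $(\ev_1,\ev_2)$.
Then the general member of $S$ has smooth domain.
\end{lemma}
\proof of Lemma \ref{lem:smoothing}.
All maps with smooth domain lie in $\rho^{-1}(\overline\cY)$. So it is enough to smooth a general member of $S$.
We do this in two steps.

{\it Step 1}: Smoothing away from the marked points.
Lift the generic point of $S$ to a smooth atlas of $\overline\cY$, and choose a curve through it whose other points lie over smooth curves.
This is possible after a finite extension of the function field.
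Now spread out and complete at a general point.
We get a map $\Spec R\to\cY$, where $R=\C[[s_1,\dots,s_q,\epsilon]]$, with the following properties.
The curve $\cC_R$ is smooth where $\epsilon\neq0$.
Over $R/\epsilon$ the map comes from a family $f$ of members of $S$, and the derivative $\partial_sf$ is surjective at both $x_1$ and $x_2$.

Let $\cC^o_R$ be the complement of the marked points.
Choose functions $z_1,z_2$ on it such that $z_i$ has a simple pole at $x_i$ and is regular at the other marked point.
Then $(z_1,z_2):\cC_R^o\to\A^2_R$ is proper, and its positive dimensional fibers are unions of bubbles.
The bundles $f^*T_X(-\mathcal D_i)$ are globally generated on every bubble, by our choice of $\ell$.
Since $\mathcal I$ is a quotient of $\cO(-\mathcal D_1)\oplus\cO(-\mathcal D_2)$ and there is no cohomology in degree $2$, we get
\[ H^1\big(\cC^o_{R/\epsilon},\,f^*T_X\otimes^{\mathbf L}\mathcal I\big)=0 .\]
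This group contains the obstructions to extending $f$ to the next order in $\epsilon$, compatibly with the given map on $\cW$.
So $f$ extends to a map $\tilde f:\cC^o_R\to X$, to all orders in $\epsilon$.

{\it Step 2}: Removing the poles at the marked points.
Let $\sigma=\sum_{i\ge1}\epsilon^i(\sigma_{i1}(z_1)+\sigma_{i2}(z_2))$, where the $\sigma_{i1}$ and $\sigma_{i2}$ are polynomials with values in $\C^q$.
The equations $s=\sigma$ cut out a formal subscheme $C^o_\sigma$ of $\cC_R^o$.
At a node $\cC_R$ has an equation $uv=\epsilon^l$.
Because $\sigma$ is divisible by $\epsilon$, the equations $s=\sigma$ can be solved uniquely for $s$.
So $C^o_\sigma$ has the same equation $uv=\epsilon^l$ there. It is therefore a flat family over $\C[[\epsilon]]$ which smooths every node.
For the same reason $z_1$ and $z_2$ are coordinates on $C^o_\sigma$ near its two punctures, and we use them to fill in the punctures.

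Suppose that $\tilde f|_{C^o_\sigma}$ extends over both punctures modulo $\epsilon^i$.
Modulo $\epsilon^{i+1}$ it has a polar part at each puncture, with values in $f^*T_X$.
Changing $\sigma_{i1}$ by $\tau(z_1)$ changes the map by $\epsilon^i\partial_sf\cdot\tau(z_1)$.
This has no pole at $x_2$. Its polar part at $x_1$ is arbitrary, because $\partial_sf$ is surjective there.
The same holds with the two points exchanged.
So we can choose $\sigma$ inductively to remove all polar parts.
The result is a formal deformation of our stable map which smooths all its nodes.
\qed

\proof of Theorem \ref{thm:finiterank}.
Let $d=a+b+m$ and $k=a+j$ with $0\le j\le m$.
Let $\cM(p,p')$ be the derived fiber of $\cM$ over $(p,p')$. It is still quasi-smooth over $\cY$, and we again call this map $\rho$.
By Lemma \ref{lem:smoothing}, the preimage of $\overline\cY$ in $\cM(p,p')$ is the closure of the locus of maps with smooth domain.
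These maps are unobstructed, so this closure has the expected dimension and $\rho$ is smooth at its generic points.
Hence $\rho^![\overline\cY]$ is its fundamental class.
This is the restriction of $[W_d]$, plus terms from classes which are not tight. By \eqref{eq:star} these terms have smaller dimension.

In the universal curve over $\fB'$ let $\mathcal N$ be the union of the bubbles and the second marked point,
and let $\mathcal N_i$ be its $i$-th infinitesimal neighborhood.
The derived pullback of $\cW$ to $\fB'\times\fB'$ is supported on the two copies of $\mathcal N$.
By Lemma \ref{lem:factor} there is an $i$ such that it maps into the two copies of $\mathcal N_i$, glued at the node.
Let $\cY'$ be the open part of $\Map_{\fB'}(\mathcal N_i,X)$ on which the degree of each bubble equals its label.
It is of finite type, and it maps to $X$ by evaluation at the second marked point.
By Lemma \ref{lem:quasismooth} we have a quasi-smooth map
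\[ \cY'\times_X\cY'\to\cY .\]
Pull back $[\overline\cY]$ along it and push the result forward by the closed embedding into $\cY'\times\cY'$.
By the K\"unneth formula we get a finite sum $\sum_\nu\gamma_\nu\times\gamma'_\nu$, where $\gamma_\nu,\gamma'_\nu\in H^{BM}_*(\cY')$.
These classes do not depend on $a$ or $b$.

Let $\cM'_k(p)$ be the derived stack of two-pointed stable maps of degree $k$ with $f(x_1)=p$,
in which the components not containing $x_1$ have total degree at most $h$.
It has a quasi-smooth restriction map $\rho'$ to $\cY'$.
The pullback of $\cM(p,p')$ to $\fB'\times\fB'$ is $\cM'_k(p)\times_X\cM'_{d-k}(p')$.
By functoriality and base change for Gysin maps, the class $D_k\cap\rho^![\overline\cY]$ is represented on $\cM'_k(p)\times\cM'_{d-k}(p')$ by
\begin{equation} \label{eq:kunneth}
\sum_\nu\rho'^!\gamma_\nu\times\rho'^!\gamma'_\nu .
\end{equation}

Under $\mu$, the stack $\cM'_k(p)$ is proper over the open subset of $\P(S_k)$ obtained by removing the sets $S_k(e)$ with $e>h$.
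By Lemma \ref{lem:dimension} the removed set has dimension less than $k-m-2\le a-2$.
So this open subset has the same Borel--Moore homology as $\P(S_k)$ in degree $2a-2$.
For $\gamma\in H_*^{BM}(\cY')$ we can therefore define $\lambda_{k,a}(\gamma)$ to be the integral of $c_1(\cO(1))^{a-1}$
over the part of $\mu_*\rho'^!\gamma$ in that degree. We define $\lambda_{d-k,b}$ in the same way using $p'$.

The number $M^j(a,b)$ depends only on the K\"unneth component in bidegree $(2a-2,2b-2)$ of the image of $D_k\cap[W_d]$ in $\P(S_k)\times\P(S_{d-k})$.
The classes which are not tight contribute nothing in this bidegree. So \eqref{eq:kunneth} gives
\[ M^j(a,b)=\sum_\nu\lambda_{a+j,a}(\gamma_\nu)\,\lambda_{b+m-j,b}(\gamma'_\nu). \]
Each term is a function of $a$ times a function of $b$.
\qed

\section{Growth of the number of curves} \label{sec:growth}

We keep the assumptions of Section \ref{sec:twopoints}.
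Let $r$ be the greatest common divisor of the degrees of tight free curves.
Two free curves can be joined at a general point and smoothed, and the result is very free if one of them is.
So every large multiple of $r$ is the degree of a tight very free curve.

\begin{theorem} \label{thm:growth}
We have $w_d=0$ unless $r$ divides $d$.
There is a $T>0$ such that $w_d=T^dd^{-m/2+o(1)}$ as $d\to\infty$ through multiples of $r$.
\end{theorem}

Two lemmas prepare the proof. We write $A\lesssim B$ if $A$ is at most a constant times $B$, and $A\asymp B$ if also $B\lesssim A$.
Let $Z_d(p,p')\subset Z_d(p)$ be the closure of the set of maps $\P^1\to X$ in $Z_d(p)$ which send $0$ to $p'$. It has dimension $d-m$. Put
\[ y_d:=(d-m)!\vol Z_d(p,p')=(d-m)!\,g(d-m,1),\qquad \widetilde M(a,b):=a!\,b!\,M(a,b). \]

\begin{lemma} \label{lem:inequalities}
Let $e$ be the degree of a tight very free curve. For large $d$ and for $b\geq2$ we have
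\[ y_d\lesssim w_d,\qquad w_d\lesssim y_{d+e},\qquad \widetilde M(a,b)\geq y_{a+m}w_b, \]
where the second constant depends on $e$.
\end{lemma}
\proof of Lemma \ref{lem:inequalities}.
The cone $Z_d(p,p')$ is a union of components of codimension $m$ of $Z_d\cap\{F(0)\wedge\hat p'=0\}$.
These equations have weight $\ell d$. So Lemma \ref{lem:bezout} and Theorem \ref{thm:volume} give the first inequality.

Let $f$ be a general member of a component of $Z_d$.
Attach a tight very free curve of degree $e$ joining $f(0)$ to $p'$.
The result can be smoothed keeping $p$ and $p'$ fixed, so $x^{\ell e}Z_d\subset Z_{d+e}(p,p')$.
Near $f$, every point of $Q_d$ satisfying the equations of $X$ is a map in the same class as $f$.
Hence $x^{\ell e}Z_d$ is a union of components, of codimension $e-m$, of the intersection of $Z_{d+e}(p,p')$ with $x^{\ell e}Q_d$.
This subspace is cut out by coordinates of weight at most $\ell(d+e)$. Lemma \ref{lem:bezout} gives the second inequality.

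Finally consider curves with two components, where the first is tight of degree $a+m$ and very free, and the second is tight of degree $b$ and free.
They are unobstructed with $p$ and $p'$ fixed, so their closure is part of the divisor $D_{a+m}$ on $W_{a+b+m}$.
This closure maps onto $\P(Z_b(p'))$. Its fiber over a very general map $f$ is birational to $\P(Z_{a+m}(p,f(0)))$,
and the pair $(p,f(0))$ is very general.
So it contributes $g(a,1)\vol(Z_b)$ to $M(a,b)$. All other contributions are non-negative.
\qed

For large $a$ we put $u_a:=w_{r\lceil a/r\rceil}>0$. We call a pair $(a,b)$ {\it allowed} if $r$ divides $a+b+m$.

\begin{lemma} \label{lem:comparable}
There is an $a_0$ such that the following hold for $a,b\ge a_0$:
\begin{enumerate}
\item $u_{a+1}\asymp u_a$.
\item $\widetilde M(a,b)\asymp u_au_b$ for allowed pairs.
\item For each $\eta>0$ there is a partition of the integers $\geq a_0$ into finitely many sets $I_\alpha$, each inside one residue class modulo $r$,
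such that $\delta$ varies by less than $\eta$ on the allowed pairs in each $I_\alpha\times I_{\alpha'}$.
\end{enumerate}
\end{lemma}
\proof of Lemma \ref{lem:comparable}.
For fixed $b$, equation \eqref{eq:LP} gives $\widetilde M(a,b)\asymp(a+1)!\,g(a+1,b)\asymp a!\,g(a,b+1)$.
By induction on $b$ we get
\begin{equation} \label{eq:fixedb}
\widetilde M(a,b)\asymp y_{a+b+m},
\end{equation}
with constants depending on $b$.

By Theorem \ref{thm:finiterank} there is a $b_0$ such that the first $b_0$ rows and the first $b_0$ columns
span the row and column spaces of $M$ and of each $M^j$.
Expressing column $b_0+1$ of $M$ in terms of the earlier ones and using \eqref{eq:fixedb}, we find that
$y_d\lesssim\max_{1\le i\le b_0}y_{d-i}$ for large $d$.
Fix a large $e_0$, and let $d$ be a large multiple of $r$.
Iterating a bounded number of times gives $y_d\lesssim y_{d'}$ for some multiple $d'$ of $r$ with $e_0\le d-d'\le e_0+b_0$.
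Both numbers $d-d'\pm r$ are degrees of tight very free curves.
So Lemma \ref{lem:inequalities} gives $y_d\lesssim w_{d'}\lesssim y_{d\pm r}$.
Hence $y_{d+r}\asymp y_d$, and using Lemma \ref{lem:inequalities} again, $y_d\asymp w_d$. This proves (1).

By the choice of $b_0$ there are constants $c^j_{ii'}$ with
\[ M^j(a,b)=\sum_{i,i'\le b_0}c^j_{ii'}\,M^j(a,i)\,M^j(i',b). \]
We have $0\le a!\,M^j(a,i)\le\widetilde M(a,i)\lesssim u_a$ by \eqref{eq:fixedb}, and similarly for the other factor.
Therefore $a!\,b!\,M^j(a,b)/(u_au_b)$ is a fixed bilinear form, evaluated on a bounded vector depending on $a$ and a bounded vector depending on $b$.
This gives the upper bound in (2).

If $r$ divides $b$ then the lower bound follows from the third inequality of Lemma \ref{lem:inequalities}.
Computing $g(a+1,b)$ in both ways from \eqref{eq:LP} gives
\begin{equation} \label{eq:step}
\widetilde M(a+1,b-1)=\frac{1+\delta(b,a)/b}{1+\delta(a+1,b-1)/(a+1)}\;\widetilde M(a,b).
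\end{equation}
Using this fewer than $r$ times extends the lower bound to all allowed pairs. This proves (2).

So $\delta$ is a ratio of two bilinear forms in bounded vectors, and on allowed pairs the denominator is bounded away from zero.
To get (3), cover the sets of these vectors by finitely many small balls.
\qed

\proof of Theorem \ref{thm:growth}.
The first statement follows from Theorem \ref{thm:volume}. Put $\phi(a):=\log u_a$.
Let $(a,b)$ be allowed with $a_0\le b\le a$.
Apply \eqref{eq:step} repeatedly to move from $(a,b)$ to $(a+b-a_0,a_0)$, and take logarithms.
The denominators contribute $O(b/a)=O(1)$ in total. By parts (1) and (2) of Lemma \ref{lem:comparable} we obtain
\begin{equation} \label{eq:additive}
\phi(a+b)-\phi(a)-\phi(b)=\sum_{j=a_0}^b\frac{\delta(j,a+b-j)}{j}+O(1),
\end{equation}
with a uniform error term.

Since $\phi(a+1)=\phi(a)+O(1)$, the left hand side is $O(\log b)$ for all $a\geq b\geq a_0$, allowed or not.
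So $\lim_{i\to\infty}2^{-i}\phi(2^ia)$ exists, is additive in $a$, and differs from $\phi(a)$ by $O(\log a)$.
In other words there is a $T>0$ with
\[ \phi(a)=a\log T-\chi(a),\qquad\chi(a)=O(\log a). \]
We have to show that $\chi(b)/\log b\to m/2$.

The left hand side of \eqref{eq:additive} equals $\chi(b)+\chi(a)-\chi(a+b)$.
Fix $b$, multiply by $r/(a\log B)$, and sum over those $a\in[b,B]$ for which $(a,b)$ is allowed.
The weights add up to $1+o(1)$ as $B\to\infty$.
In the term $\chi(a)-\chi(a+b)$ we may replace $b$ by the nearest multiple of $r$, at the cost of a bounded error.
Summation by parts then shows that its weighted sum tends to $0$.
On the right hand side we substitute $i=a+b-j$, which differs from $a$ by at most $b$. We get
\begin{equation} \label{eq:average}
\limsup_{B\to\infty}\Big|\,\chi(b)-\frac{r}{\log B}\sum_{j\le b,\ i\le B}\frac{\delta(j,i)}{ij}\,\Big|=O(1)
\end{equation}
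uniformly in $b$. Here the sum is over allowed pairs with $i,j\geq a_0$.

Let $b_\nu\to\infty$ be a sequence along which $\chi(b_\nu)/\log b_\nu$ converges, with limit $c$.
Fix $\eta>0$ and take the partition from part (3) of Lemma \ref{lem:comparable}.
After passing to a subsequence, the limits
\[ \lambda_\alpha:=\lim_{\nu\to\infty}\frac1{\log b_\nu}\sum_{i\in I_\alpha,\ i\le b_\nu}\frac1i \]
exist. Choose $i_\alpha\in I_\alpha$ for each $\alpha$.
In \eqref{eq:average} let $B$ tend to infinity along our sequence.
Then divide by $\log b$ and let $b$ tend to infinity along the same sequence. This gives
\[ \Big|\,c-r\sum_{\alpha,\alpha'}\lambda_\alpha\lambda_{\alpha'}\,\delta(i_\alpha,i_{\alpha'})\,\Big|\le\eta, \]
where the sum is over the $\alpha,\alpha'$ for which $(i_\alpha,i_{\alpha'})$ is allowed.

The weights $r\lambda_\alpha\lambda_{\alpha'}$ are symmetric.
They add up to $1$, because each residue class has logarithmic density $1/r$.
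By \eqref{eq:symmetry} the weighted sum is exactly $m/2$. Since $\eta$ was arbitrary, $c=m/2$.
\qed

\section{Log Kodaira dimension and quantum periods} \label{sec:logkodaira}

The {\it Iitaka dimension} $\kappa(D)$ of a $\Q$-divisor is the largest dimension of the image of the rational map given by a multiple of $D$.
It is $-\infty$ if no positive multiple has a section.

\begin{theorem} \label{thm:main}
Let $X$ be a smooth projective variety of dimension $n$, let $L$ be an ample $\Q$-divisor, and put $\kappa=\kappa(K_X+L)$.
\begin{enumerate}
\item $\kappa=-\infty$ if and only if $p_\beta\neq0$ for some $\beta$ with $c_1(\beta)>L\cdot\beta$.
\item If $\kappa=n$ then $w_d=0$ for all $d\geq2$.
\item If $0\le\kappa<n$ then there is an integer $r\geq1$ and a real number $T>0$ such that $w_d=0$ unless $r$ divides $d$, and
\[ w_d=T^d\,d^{-(n-\kappa)/2+o(1)} \]
as $d\to\infty$ through multiples of $r$.
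\end{enumerate}
\end{theorem}
\proof of Theorem \ref{thm:main}.
Choose $\Theta\sim_\Q L$ with $(X,\Theta)$ klt.
By \cite{BCHM} there is a terminating minimal model program $X\dashrightarrow X'$ for $K_X+\Theta$.
Let $X^o\subset X$ be the open set which is untouched by all of its steps. It is a big open subset of $X'$.

If $\kappa=-\infty$ then $K_X+\Theta$ is not pseudo-effective \cite[Theorem D]{BCHM}, and $X'$ is a Mori fiber space.
By Theorem \ref{thm:smoothlocus} a general fiber contains a free curve lying in $X^o$.
This curve is free in $X$, and $K_X+L$ is negative on it. So \eqref{eq:star} fails.
If $\kappa\geq0$ then $K_X+L$ is non-negative on free curves, so \eqref{eq:star} holds.
Now (1) follows from Theorem \ref{thm:volume}.

Suppose that $\kappa\geq0$. By the base point free theorem, $K_{X'}+\Theta$ is the pullback of an ample $\Q$-divisor $H$
under a fibration $X'\to S$ with $\dim S=\kappa$.
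Choose a resolution $\pi:\widetilde X\to X$ of $X\dashrightarrow X'$ which is an isomorphism over $X^o$ and for which $\widetilde X\setminus X^o$ is a divisor.
Each step of the program strictly increases the discrepancies of the divisors centered in its exceptional locus \cite[Lemma 3.38]{KM}. Hence
\[ \pi^*(K_X+L)\sim_\Q H+G, \]
where $G$ is effective with support exactly $\widetilde X\setminus X^o$.
So a curve meeting $X^o$ is tight if and only if it lies in $X^o$ and is contracted in $S$.
If $\kappa=n$ then no such curve passes through a very general point, and Theorem \ref{thm:volume} gives (2).

Let $0\le\kappa<n$. Let $Y\subset X'$ and $\widetilde Y\subset\widetilde X$ be the fibers over a very general point of $S$, and put $Y^o=Y\cap X^o$.
The pair $(Y,\Theta|_Y)$ is klt with trivial log canonical class and big boundary, so $Y$ is of Fano type.
By Theorem \ref{thm:smoothlocus} the big open set $Y^o$ contains a very free curve.

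Choose a small effective $\pi$-exceptional $\Q$-divisor $E$ such that $\pi^*L-E$ is ample, and let $\widetilde L$ be its restriction to $\widetilde Y$. Then
\[ K_{\widetilde Y}+\widetilde L\sim_\Q(G+K_{\widetilde X/X}-E)|_{\widetilde Y} \]
is effective with support $\widetilde Y\setminus Y^o$.
So $(\widetilde Y,\widetilde L)$ satisfies the assumptions of Section \ref{sec:twopoints} with $m=n-\kappa$.
For a very general $p\in Y^o$, the tight curves through $p$ are the same for $(X,L)$ and for $(\widetilde Y,\widetilde L)$, and they have the same degrees.

The map from stable maps in $\widetilde Y$ based at $p$ to stable maps in $X$ never contracts the component through $x_1$,
because $\widetilde Y\to X$ is an embedding near $p$.
So it pulls back $\psi_1$ to $\psi_1$, and the volumes of the cones $Z_d$ agree.
By Theorem \ref{thm:volume} the two polarized varieties have the same numbers $w_d$.
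Now (3) follows from Theorem \ref{thm:growth}.
\qed

A {\it symplectic deformation equivalence} between smooth projective varieties is a diffeomorphism $\varphi:X_1\to X_2$
such that the pullback of a K\"ahler form on $X_2$ is joined to a K\"ahler form on $X_1$ by a path of symplectic forms.

\begin{corollary} \label{cor:invariance}
Let $\varphi:X_1\to X_2$ be a symplectic deformation equivalence.
Let $L_1$ and $L_2$ be ample $\Q$-divisors with $\varphi^*[L_2]=[L_1]$ in $H^2(X_1,\Q)$.
Then
\[ \kappa(K_{X_1}+tL_1)=\kappa(K_{X_2}+tL_2)\quad\text{for all rational $t>0$.} \]
In particular this holds if $X_1$ and $X_2$ are symplectomorphic for K\"ahler forms in the classes $[L_1]$ and $[L_2]$.
\end{corollary}
\proof of Corollary \ref{cor:invariance}.
The map $\varphi$ preserves $c_1$, the class of the polarization and the numbers $p_\beta$.
By Theorem \ref{thm:main} these determine the Iitaka dimension.
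\qed

\begin{corollary} \label{cor:affine}
For $i=1,2$ let $A_i=X_i\setminus D_i$, where $X_i$ is smooth and projective and $D_i$ is a reduced ample simple normal crossing divisor.
Suppose that there is a symplectic deformation equivalence $X_1\to X_2$ which pulls back $[D_2]$ to $[D_1]$.
Then $\overline{\kappa}(A_1)=\overline{\kappa}(A_2)$.
\end{corollary}
\proof of Corollary \ref{cor:affine}.
By definition $\overline{\kappa}(A_i)=\kappa(K_{X_i}+D_i)$, so Corollary \ref{cor:invariance} applies.
\qed

\begin{corollary} \label{cor:fano}
Let $X$ be a Fano manifold of dimension $n$, and let $1+\sum_{d\geq2}w_dt^d$ be its regularized quantum period.
Then infinitely many $w_d$ are non-zero, and these satisfy $w_d=T^dd^{-n/2+o(1)}$ for some $T>0$.
So Fano manifolds with the same quantum period have the same dimension.
\end{corollary}
\proof of Corollary \ref{cor:fano}.
Take $L=-K_X$ in Theorem \ref{thm:main}. Then every class is tight and $\kappa=0$.
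\qed

\section{Appendix : mapping stacks and Gysin maps}

Here we state the results about derived stacks which were used in Section \ref{sec:twopoints}.
Artin stacks are allowed to be higher stacks.
A morphism of derived Artin stacks is {\it quasi-smooth} if its relative tangent complex is perfect and the fibers of this complex lie in cohomological degrees $\le1$.

Let $\fB$ be a smooth Artin stack, let $\cW\to\fB$ be proper and representable, and let $X$ be a smooth projective variety.
The map $\cW\to\fB$ need not be flat, but it has finite Tor-dimension because $\fB$ is smooth.
By \cite[Theorem 5.1.1]{HLP}, $\Map_\fB(\cW,X)$ is a derived Artin stack locally of finite type.
Its formation commutes with derived base change.
Its tangent complex relative to $\fB$ at a map $f$ is $R\Gamma(\cW_b,f^*T_X)$, where $\cW_b$ is the derived fiber.

We use Borel--Moore homology $H^{BM}_*$ with rational coefficients, as constructed for derived Artin stacks in \cite{Kh}.
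It depends only on the underlying reduced stack and has the following properties:
\begin{enumerate}
\item There are pushforwards for proper maps of Deligne--Mumford type, and there is the usual long exact sequence of a closed substack.
\item A stack of pure dimension $i$ has no homology above degree $2i$.
In that degree the homology is freely generated by the classes of the irreducible components.
\item A quasi-smooth map $\rho$ has a Gysin map $\rho^!$, which is the ordinary pullback when $\rho$ is smooth.
Gysin maps are compatible with composition, exterior products, derived base change and proper pushforward.
In particular $\rho^!$ sends classes supported on a closed substack to classes supported on its preimage.
\end{enumerate}
For stacks of finite type the groups are finite dimensional and the K\"unneth formula holds.
This follows from the case of schemes by smooth descent.

\begin{lemma} \label{lem:quasismooth}
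Let $\cW\to\cW'$ be a closed embedding of derived stacks which are proper, representable and of finite Tor-dimension over $\fB$.
Suppose that their fibers have dimension at most $1$.
Then the restriction map $\Map_\fB(\cW',X)\to\Map_\fB(\cW,X)$ is quasi-smooth.
\end{lemma}
\proof of Lemma \ref{lem:quasismooth}.
The relative tangent complex at $f$ is $R\Gamma(\cW'_b,f^*T_X\otimes J)$, where $J$ is the homotopy fiber of $\cO_{\cW'_b}\to\cO_{\cW_b}$.
This map is surjective on $H^0$, so $J$ lies in degrees $\le0$.
Its support has dimension at most $1$, so its cohomology lies in degrees $\le1$.
\qed

\begin{lemma} \label{lem:factor}
Let $\cC$ be an ordinary algebraic stack of finite type and let $\mathcal N\subset\cC$ be closed.
Let $\cW\to\cC$ be a closed embedding of a derived stack with bounded structure sheaf, whose image lies in $\mathcal N$ as a set.
Then it factors through some infinitesimal neighborhood of $\mathcal N$.
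\end{lemma}
\proof of Lemma \ref{lem:factor}.
The map factors through the derived formal completion of $\cC$ along $\mathcal N$.
By \cite[Section 2.1]{HLP} this completion is the filtered colimit of the ordinary infinitesimal neighborhoods.
Since $\cO_\cW$ is bounded, the spaces of lifts to these neighborhoods are uniformly truncated.
So they are computed by a finite limit over a smooth hypercover of $\cW$ by affine schemes.
Finite limits commute with filtered colimits, and so there is a lift to one of the neighborhoods.
\qed

\end{document}
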